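# Mazur's conjecture for generalized Heegner classes at an arbitrary prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be any prime and $f$ a newform of even weight without complex multiplication by a subfield of $\mathbb Q(\mu_{p^\infty})$. Under the Heegner hypothesis away from $p$, we show that the generalized Heegner classes of $f$ are non-zero, even locally at $p$, for all but finitely many anticyclotomic characters of $p$-power conductor. We deduce that the corresponding Bloch–Kato Selmer groups have dimension one.

## 1. Introduction

This article concerns the non-triviality of CM cycles along anticyclotomic towers. CM points of conductor $p^n$ approach the ordinary locus of the modular curve as $n$ grows, even when all of them have supersingular reduction. We take their limit, which is an ordinary point over a large valued field, and show that it is generic. This makes Serre–Tate theory available at primes which do not split in the CM field.

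Mazur [Ma] conjectured that Heegner points are generically non-torsion in the anticyclotomic $\mathbb Z_p$-extension. This was proved by Cornut and Vatsal ([Co1], [Va], [CV]). In higher weight, Howard obtained an analogue for $\ell$-adic coefficients with $\ell\ne p$ in [Ho1]. For $p$-adic coefficients, which Iwasawa theory requires, two cases have been treated. For $p$-ordinary forms satisfying residual hypotheses, Howard [Ho2] deduced non-triviality from weight two by means of Hida families. For $p$ split, it was proved by Castella–Hsieh [CH] and Burungale [Bur]. For non-split $p$ there are formulas for Abel–Jacobi images ([AI], [FW]), but to our knowledge non-vanishing has remained open for non-ordinary forms. Marannino and Zerman [MZ, §1.5] point out that it would have to be postulated in order to extend their results on the main conjecture to higher weight at inert primes.

To state our result, fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and $\mathbb C_p$. Let $f=\sum a_nq^n$ be a newform of even weight $k\ge2$ on $\Gamma_0(N)$, and $V$ the self-dual twist of its $p$-adic Galois representation. Let $K$ be an imaginary quadratic field, $\widehat K^\times$ its group of finite idèles, and $\mathfrak p$ the prime induced by $K\subset\mathbb C_p$.

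A *character of type* $j$ is a locally constant homomorphism $\chi:\widehat K^\times\to\overline{\mathbb Q}^\times$, trivial on $\widehat{\mathbb Q}^\times$ and on the local units away from $p$, with $\chi(\alpha)=(\alpha/\bar\alpha)^{-j}$ for $\alpha\in K^\times$. We regard $\hat\chi(g)=\chi(g)(g_{\mathfrak p}/\bar g_{\mathfrak p})^j$ as a character of $G_K$ and put $V_\chi=V\otimes\hat\chi$. Let $\Xi$ be the set of characters of type $j$ with $|j|<k/2$. Each $\chi\in\Xi$ of large conductor has a generalized Heegner class $z_\chi\in H^1(K,V_\chi)$; see §3.1.

**Assumption 1.1.** (a) Every prime $\ell\neq p$ dividing $N$ splits in $K$. (b) The form $f$ does not have CM by a subfield of $\mathbb Q(\mu_{p^\infty})$.

This is in force throughout. Condition (b) is automatic if $p^2\nmid N$. The following statement collects Theorem 4.1, Theorem 5.1 and Corollary 5.3.

**Theorem 1.2.** *For all but finitely many $\chi\in\Xi$:*

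1. *the image $\mathrm{loc}_{\mathfrak p}z_\chi$ of $z_\chi$ in $H^1(K_{\mathfrak p},V_\chi)$ is non-zero;*
2. *the Bloch–Kato Selmer group $H^1_f(K,V_\chi)$ is the line spanned by $z_\chi$;*
3. $H^2(\mathcal O_K[1/pN],V_\chi)=0$.

*In particular, if $K_n$ is the $n$-th layer of the anticyclotomic $\mathbb Z_p$-extension, then $\dim H^1_f(K_n,V)-p^n$ is constant for large $n$.*

The prime $p$ may be split, inert or ramified, it may equal $2$, and it may divide $N$ to any power. Nothing is assumed about the slope of $f$ or its residual representation. We do not treat Shimura curves or characters ramified away from $p$, and we give no bound for the exceptional set.

In the split case, the logarithms of the $z_\chi$ are values of a single Iwasawa function, obtained from $p$-adic powers of the Gauss–Manin connection on the ordinary locus. Andreatta and Iovita [AI] showed that such powers can also be evaluated at supersingular CM points of large conductor. Their function is only locally analytic, however, so Weierstrass preparation does not compare different conductors. We show instead that infinitely many vanishing classes would give, in the limit, a linear relation between Serre–Tate expansions of $f$ at algebraically independent points.

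Some ingredients are borrowed. The use of Galois conjugation and the separate treatment of the genus subgroup come from Cornut and Vatsal. The André–Oort conjecture was applied to the weight two problem in [Co2]. The reduction to linear independence of translates follows Hida [Hi].

The article is arranged as follows. In §2 we relate the vanishing of a cycle class to integrals on discs, at arbitrary level. In §3 we introduce the CM points and their limits. In §4, the technical core, we prove non-vanishing. In §5 we bound the Selmer groups.

## 2. Cycles supported on discs.

### 2.1. Sheaves and cycle classes.

Write $r=k-2$ and $N=N_0p^s$ with $p\nmid N_0$. Fix $m\ge3$ prime to $pN$. Let $Y/\mathbb Q$ classify elliptic curves with a cyclic subgroup of order $N$ and a basis of the $m$-torsion. Let $X$ be its compactification and $\mathcal E$ the universal curve. Let $Y'$ be the smooth affine curve over $\mathbb Z_p$ defined in the same way with $N_0$ in place of $N$. With $\mathcal H$ the relative de Rham cohomology of $\mathcal E$, set
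$$\mathbb L=\mathrm{Sym}^r(T_p\mathcal E)\otimes(\wedge^2T_p\mathcal E)^{-r/2},\qquad \mathcal L=\mathrm{Sym}^r\mathcal H\otimes(\wedge^2\mathcal H)^{-r/2}.$$
A quasi-isogeny identifies the corresponding fibres of $\mathbb L[1/p]$ and of $\mathcal L$, and scalars act trivially. The sheaf $\mathcal L$ carries a connection $\nabla$, a horizontal pairing, and a Hodge filtration with jumps $-r/2,\dots,r/2$. We view $f$ as $\omega_f\in H^0(X,\omega^r\otimes\Omega^1_X)$.

Let $F\subset\mathbb C_p$ be a large enough finite extension of $\mathbb Q_p$, with integers $\mathcal O$. We realize $V$ as the $f$-isotypic part of the $\mathrm{GL}_2(\mathbb Z/m)$-invariants of $H^1(\overline Y,\mathbb L(1))\otimes F$. Let $\mathrm{pr}$ be the projector onto $V$, and $T\subset V$ the image of the integral cohomology. For $\ell\nmid pNm$ the Hecke correspondence acts on $V$ by $\tilde a_\ell=\ell^{-r/2}a_\ell$, and an arithmetic Frobenius $\Phi$ satisfies $\Phi^2-\tilde a_\ell\Phi+\ell=0$. By Deligne, Carayol and Saito [Sa]:

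**(W)** *At every finite place, including $p$, the kernel of monodromy in the Weil–Deligne representation of $V$ has weights $\le-1$.*

For a finite set of points $Z$ we have the Gysin sequence
$$0\to H^1(\overline Y,\mathbb L(1))\to H^1(\overline Y\setminus Z,\mathbb L(1))\to\bigoplus_{y\in Z}\mathbb L_y\to0.\tag{2.1}$$
Suppose that $Z$ is defined over a field $L$ and that $G_L$ acts on $D\in\bigoplus\mathbb L_y\otimes F$ by a character $\rho^{-1}$. The boundary map followed by $\mathrm{pr}$ then gives a class $\mathrm{cl}(D)\in H^1(L,V\otimes\rho)$.

### 2.2. A vanishing criterion.

Let $L\subset\mathbb C_p$ be a finite extension of $F$. For a de Rham $F$-representation $W$ of $G_L$ put $W_{\rm dR}=(W\otimes_FB_{\rm dR})^{G_L}\otimes_L\mathbb C_p$. This functor is exact. The space $W_{\rm dR}$ has a Hodge filtration and, through $D_{\rm pst}$, a linear action of the Weil–Deligne group.

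Let $B_1,\dots,B_t\subset Y^{\rm an}$ be disjoint open discs on which $\mathcal L$ has a horizontal basis, and choose points $o_i\in B_i$. For $y\in B_i$ and $w\in\mathcal L_y$, let $\tilde w$ be the horizontal extension of $w$ to $B_i$. Let $Z\subset\bigcup B_i(L)$ be a finite set of points at which $\mathcal E$ has good reduction.

**Proposition 2.1.** *Let $D\in\bigoplus_{y\in Z}\mathbb L_y\otimes F$ span a $G_L$-stable line, and let $D^{\rm dR}=\sum(y,w_y)$ span $(FD)_{\rm dR}$. Assume that $\sum_{y\in Z\cap B_i}\tilde w_y=0$ for every $i$. If $\mathrm{cl}(D)=0$, then*
$$\sum_i\sum_{y\in Z\cap B_i}\int_{o_i}^y\langle\omega_f,\tilde w_y\rangle=0.$$

For $p\nmid N$ this is essentially the computation of [BDP, §3]; see also [AI, §7.1]. To allow any level we use the following results on Hyodo–Kato cohomology, taken with coefficients in $\breve{\mathbb Q}_p$.

- For an algebraic variety over $L$, the group $H^i_{\rm HK}$ is $D_{\rm pst}$ of étale cohomology, compatibly with de Rham cohomology and Gysin sequences ([Be], [DN]).
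- Smooth rigid spaces have a functorial complex $R\Gamma_{\rm HK}$, with Frobenius, monodromy and Galois action, such that $R\Gamma_{\rm HK}\widehat\otimes\,\mathbb C_p\simeq R\Gamma_{\rm dR}$ ([CN, Thm. 4.6]).
- The two theories agree on algebraic varieties, compatibly with these structures ([Sh, §1.2]).

**Lemma 2.2.** *Let $\mathcal X/L$ be a smooth variety and $\mathcal U\subset\mathcal X^{\rm an}$ an open subspace defined over $L$. The kernel of $H^i_{\rm dR}(\mathcal X_{\mathbb C_p})\to H^i_{\rm dR}(\mathcal U_{\mathbb C_p})$ is a Weil–Deligne subrepresentation.*

*Proof.* Finite-dimensional $\breve{\mathbb Q}_p$-subspaces of $\mathbb C_p$ are topological direct summands. Hence the uncompleted product $H^i_{\rm HK}(\mathcal U)\otimes\mathbb C_p$ injects into $H^i_{\rm dR}(\mathcal U_{\mathbb C_p})$. So our kernel is the base change of the kernel of $H^i_{\rm HK}(\mathcal X)\to H^i_{\rm HK}(\mathcal U)$, which is stable under Frobenius, monodromy and $G_L$. ∎

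*Proof of Proposition 2.1.* We may enlarge $L$. Choose a coordinate $z$ on $B_i$ centred at $o_i$, and a concentric closed disc $B_i'\subset B_i$ containing $Z\cap B_i$. Put $U=Y^{\rm an}\setminus\bigcup B_i'$ and $M=H^1_{\rm dR}(Y\setminus Z,\mathcal L)(1)$. Let $M_0\subset M$ be the kernel of restriction to $U$.

Cohomology with coefficients in $\mathcal L$ is cut out from that of $\mathcal E^r$, up to a twist, by a character of $\{\pm1\}^r\rtimes\mathfrak S_r$. By Lemma 2.2, $M_0$ is therefore a Weil–Deligne subrepresentation. Horizontal sections on $B_i\setminus B_i'$ extend to $B_i$, and $H^1_{\rm dR}(B_i,\mathcal L)=0$. By Mayer–Vietoris and GAGA, $H^1_{\rm dR}(Y,\mathcal L)$ injects into $H^1_{\rm dR}(U,\mathcal L)$. Thus the residue map is injective on $M_0$.

Cover $X^{\rm an}$ by the $B_i$ and the complement of the $B_i'$. Define a cocycle of the logarithmic de Rham complex by $0$ on this complement and by
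$$\sum_{y\in Z\cap B_i}\tilde w_y\frac{dz}{z-z(y)}\ \text{ on }B_i,\qquad g_i=\sum_{y\in Z\cap B_i}\tilde w_y\log\Big(1-\frac{z(y)}z\Big)\ \text{ on }B_i\setminus B_i'.$$
The cocycle condition follows from $\sum\tilde w_y=0$. Its class $\xi$ lies in $M_0$ and has residue $D^{\rm dR}$. Consequently $D^{\rm dR}\mapsto\xi$ is a Weil–Deligne morphism $(FD)_{\rm dR}\to M$.

Since $\mathrm{cl}(D)=0$, the line $FD$ lifts equivariantly to the middle term of (2.1) modulo $\ker\mathrm{pr}$. This gives a second Weil–Deligne lift $\xi'\in M/(\ker\mathrm{pr})_{\rm dR}$ of $D^{\rm dR}$, and $\xi'$ lies in $\mathrm{Fil}^{-r/2}$. The difference of the two lifts is a morphism $(FD)_{\rm dR}\to V_{\rm dR}$. Its source has weight $0$ and trivial monodromy, so it vanishes by (W).

Let $\lambda$ be the projection of $M$ to $H^1(X,\omega^{-r})$, followed by Serre duality against $\omega_f$. It kills $\mathrm{Fil}^{-r/2}M$, and it kills $(\ker\mathrm{pr})_{\rm dR}$ by Hecke equivariance. Hence $\lambda(\xi)=0$. On the other hand, $\lambda(\xi)$ is up to sign the sum of the annular residues of $\langle\omega_f,g_i\rangle$. For $G$ analytic on $B_i$, the residue of $\log(1-z(y)/z)\,dG$ is $G(o_i)-G(y)$. The proposition follows. ∎

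## 3. CM points of $p$-power conductor and their limits.

### 3.1. The classes $z_\chi$.

For a lattice $\Lambda\subset K$ let $E_\Lambda=\mathbb C/\Lambda$, an elliptic curve over $\overline{\mathbb Q}$. The identity of $\mathbb C$ induces *natural* quasi-isogenies between these curves, and we use them to identify all their fibres. Write $\omega,\eta$ for an eigenbasis of the common de Rham cohomology under $K$, with $\omega$ holomorphic. Given $|j|<k/2$, fix non-zero vectors $v$ and $w$ in the common fibres of $\mathbb L\otimes F$ and $\mathcal L$ on which $\alpha\in K^\times$ acts by $(\alpha/\bar\alpha)^j$. Then $w$ is proportional to $\omega^i\eta^{r-i}$ for some $0\le i\le r$.

Write $\mathcal O_K=\mathbb Z+\mathbb Z\vartheta$ and $K_p=K\otimes\mathbb Q_p$, and put
$$O_n=\mathbb Z+p^n\mathcal O_K,\qquad S_n=(O_n\otimes\mathbb Z_p)^\times,\qquad U_n=\{u\in\widehat O_n^\times:u\equiv1\bmod m\}.$$
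Fix an ideal $\mathfrak N$ with $\mathcal O_K/\mathfrak N\cong\mathbb Z/N_0$ and a basis of $m^{-1}\mathcal O_K/\mathcal O_K$. For $n>s$, these data and the subgroup $O_{n-s}/O_n$ make $E_{O_n}$ into a point $x_n\in Y(\overline{\mathbb Q})$. Idèles act on lattices with level structure, and $U_n$ fixes $x_n$.

For $\alpha\in K^\times$ we have $(gx_n,v)=(\alpha gx_n,(\alpha/\bar\alpha)^jv)$. By the main theorem of complex multiplication, the Artin symbol of $g'$ sends $(gx_n,v)$ to $(g'^{-1}gx_n,(g'_{\mathfrak p}/\bar g'_{\mathfrak p})^{-j}v)$.

Let $\chi$ have type $j$, and let $n=n(\chi)$ be minimal such that $\chi$ is trivial on $S_n$. Only finitely many $\chi\in\Xi$ have a given $n(\chi)$. For $n>s$, the group $G_K$ acts by $\hat\chi^{-1}$ on
$$D_\chi=\sum_{g\in\widehat K^\times/K^\times U_n}\chi(g)^{-1}(gx_n,v),$$
and we put $z_\chi=\mathrm{cl}(D_\chi)$. This is the sheaf-theoretic form, as in [JLZ], of the construction of [BDP] and [CH].

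### 3.2. Canonical subgroups and the depleted primitive.

Let $h(E)\in[0,1]$ be the truncated valuation of the Hasse invariant of $E$.

**Lemma 3.1.** *Let $g\in\widehat K^\times$ and $E_n=E_{gO_n}$. For $n\ge1$ we have $h(E_n)\le p^{1-n}/(p+1)$, and the natural isogeny $E_n\to E_{n-1}$ is the quotient by the canonical subgroup. It is congruent to Frobenius modulo $p^{1/2}$, and acts on Néron differentials by an element of valuation $1-h(E_n)$.*

*Proof.* We have $E_n\cong E_{n-1}/C$, where $C$ has order $p$ and is not stable under $\mathrm{End}(E_{n-1})$. So $C$ is not canonical. By the theorem of Katz–Lubin ([Ka1, Thm. 3.10.7], [Buz, Thm. 3.3]),
$$h(E_n)=\min\big(h(E_{n-1})/p,\ 1/(p+1)\big),$$
and $E_{n-1}[p]/C$ is the canonical subgroup of $E_n$. The quotient by it is Frobenius modulo $p^{1-h(E_n)}$. Its dual is therefore congruent to Verschiebung, which acts on differentials by the Hasse invariant. ∎

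For $b\in\mathbb Z[1/p]$ and $n$ large put $\gamma_n(b)=1+bp^n\vartheta\in K_p^\times$. For $n\ge2e>0$ this induces an isomorphism $p^{-e}\mathbb Z/\mathbb Z\cong S_{n-e}/S_n$.

Call the $p$ points $g\gamma_n(b)x_n$, $b\in p^{-1}\mathbb Z/\mathbb Z$, the *neighbours* of $x=gx_n$. They have the same quotient in $Y'$ by their canonical subgroups. By Lemma 3.1 their images under Frobenius agree modulo $p^{1/2}$, so they are congruent in $Y'$ modulo $p^{1/(2p)}$. The natural quasi-isogenies between them reduce to the identity over $\overline{\mathbb F}_p$. By functoriality of the crystalline–de Rham comparison [BO], they induce parallel transport. Thus the horizontal extension of $w$ from $x$ takes the value $w$ at every neighbour.

Let $B(x)$ be the open disc of radius $|p|^{1/(4p)}$ about $x$ in its residue disc in $Y'$. For large $n$, the function $h$ is constant and small on $B(x)$. The canonical subgroup of order $p^s$ then lifts $B(x)$ to a disc in $Y^{\rm an}$, which contains the neighbours of $x$ by Lemma 3.1. Integrating in this disc, define
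$$P(x)=\frac1p\sum_{y\text{ neighbour of }x}\int_y^x\langle\omega_f,\tilde w\rangle.$$
This does not depend on the level $m$ structure.

**Proposition 3.2.** *If $n=n(\chi)$ is large and $\mathrm{loc}_{\mathfrak p}z_\chi=0$, then*
$$\sum_{g\in\widehat K^\times/K^\times\widehat O_n^\times}\chi(g)^{-1}P(gx_n)=0.$$

*Proof.* The de Rham comparison commutes with quasi-isogenies. So $v$ and $w$ differ by a single period, independent of the point, and $\sum\chi(g)^{-1}(gx_n,w)$ spans $(FD_\chi)_{\rm dR}$. Two discs $B(gx_n)$ are equal or disjoint. As $\chi$ is non-trivial on $S_{n-1}/S_n$, the horizontal sections $\chi(g)^{-1}\tilde w$ sum to zero over each set of neighbours. Proposition 2.1 therefore applies. For the same reason the base point can be chosen separately for each set of neighbours. Averaging it over that set gives the formula. ∎

### 3.3. The limit points.

Let $\mathfrak U$ be a non-principal ultrafilter on an infinite set of positive integers. Let $C_{\mathfrak U}$ be the ring of bounded sequences in $\mathbb C_p$ modulo those tending to $0$ along $\mathfrak U$. It is a complete algebraically closed valued field containing $\mathbb C_p$. We write $\lim$ for the class of a sequence.

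Integral points of an affine scheme of finite type over $\mathbb Z_p$ have limits. Hence so do elliptic curves with good reduction and level structure, their torsion points of fixed order, isogenies of fixed degree, and bounded de Rham classes. The Weil pairing shows that a limit of bases of torsion points is a basis.

For an idèle $\delta$ and $b\in\mathbb Z[1/p]$ put
$$x_\delta=\lim\delta x_n,\qquad x_\delta*b=\lim\delta\gamma_n(b)x_n.$$
Let $E_\delta$ be the curve underlying $x_\delta$. The limits $\varepsilon_1,\varepsilon_2$ of $\delta_p$ and $\delta_pp^n\vartheta$ form a basis of $T_pE_\delta$.

**Lemma 3.3.** *The curve $E_\delta$ has ordinary reduction, and $\varepsilon_2$ generates the Tate module of its formal group. The point $x_\delta*b$ is the quasi-isogenous curve with $p$-adic Tate module $\langle\varepsilon_1+b\varepsilon_2,\varepsilon_2\rangle$, the same data away from $p$, and the level structure at $p$ generated by $p^{-s}\varepsilon_2$.*

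*Proof.* By Lemma 3.1 the Hasse invariant of $E_\delta$ is a unit, and $p^{-l}\varepsilon_2$ generates a lift of the kernel of the $l$-th power of Frobenius. Multiplication by $\gamma_n(b)$ sends $1$ and $p^n\vartheta$ to $1+bp^n\vartheta$ and $p^n\vartheta+bp^{2n}\vartheta^2$. For large $n$, dropping the term $bp^{2n}\vartheta^2$ does not change the lattice that these generate. ∎

**Proposition 3.4.** *Let $\delta_1,\dots,\delta_t$ be idèles whose components at $p$ are units with distinct classes in $K_p^\times/K^\times\mathbb Q_p^\times$. Then the modular invariants $\mathbf j(x_{\delta_1}),\dots,\mathbf j(x_{\delta_t})$ are algebraically independent over $\overline{\mathbb Q}$.*

*Proof.* Let $R$ be a non-zero polynomial over $\mathbb Z$ and $R_n=R(\mathbf j(\delta_1x_n),\dots,\mathbf j(\delta_tx_n))$. We must show that $\lim R_n\ne0$.

*Step 1: $R_n\neq0$ for large $n$.* We use the André–Oort conjecture for powers of the modular curve ([Ed], [Pi]): the Zariski closure of a set of CM points is a finite union of special subvarieties. On a proper special subvariety, either a coordinate is constant or two coordinates are related by an isogeny of fixed degree.

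Suppose that $R_n=0$ infinitely often. Since the conductors grow, there are $a\ne a'$ and, for infinitely many $n$, elements $\alpha_n\in K^\times$ such that $\alpha_n\delta_aO_n\subset\delta_{a'}O_n$ with fixed index. The $\alpha_n$ have fixed norm and lie in a fixed fractional ideal, so some value $\alpha$ occurs infinitely often. Then
$$\alpha\,\delta_{a,p}/\delta_{a',p}\in\bigcap_nO_n\otimes\mathbb Z_p=\mathbb Z_p,$$
contrary to the hypothesis.

*Step 2: the $R_n$ are values of one power series.* Put $E_n=E_{O_n}$ and $E_{a,n}=E_{\delta_aO_n}$. Multiplication by $\delta_{a,p}$ gives an isomorphism $\theta_{a,0}:E_0[p^\infty]\to E_{a,0}[p^\infty]$ over $\mathcal O_{\mathbb C_p}$. Indeed it is a prime-to-$p$ quasi-isogeny composed with an element of $S_0$. Dividing by the subgroup $p^{-n}O_n/O_0$ and by its image, we get isomorphisms $\theta_{a,n}:E_n[p^\infty]\to E_{a,n}[p^\infty]$. They commute with the natural isogenies to $E_0$ and $E_{a,0}$.

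These isogenies reduce to the $n$-th power of Frobenius. So the reduction of $(E_n,E_{a,n},\theta_{a,n})$ is the $(-n)$-th Frobenius twist of the reduction of $(E_0,E_{a,0},\theta_{a,0})$. The latter is defined over a finite field. After restricting $n$ to a congruence class belonging to $\mathfrak U$, the reduction $(\bar E,\bar E_a,\bar\theta_a)$ is thus independent of $n$.

Let $W(\overline{\mathbb F}_p)[[u]]$ be the deformation ring of $\bar E$. By the Serre–Tate theorem, $\bar\theta_a$ identifies it with that of $\bar E_a$. Let $J_a(u)$ be the modular invariant of the resulting deformation of $\bar E_a$. If $u_n$ is the parameter of $E_n$, then $\mathbf j(\delta_ax_n)=J_a(u_n)$.

*Step 3: $|u_n|\to1$.* If $\bar E$ is supersingular, the Hasse invariant lies in $(p,u)$, and $h(E_n)\to0$. If $\bar E$ is ordinary, take $1+u$ to be the Serre–Tate coordinate; the $1+u_n$ are then distinct roots of unity.

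By Step 1 the series $R(J_1,\dots,J_t)$ is non-zero. By Weierstrass preparation and Step 3, $|R_n|$ tends to its Gauss norm. ∎

## 4. Non-vanishing of the Heegner classes.

**Theorem 4.1.** *We have $\mathrm{loc}_{\mathfrak p}z_\chi\ne0$ for all but finitely many $\chi\in\Xi$.*

The proof is given in §4.3. We first attach measures to the limit points and show that they are independent.

### 4.1. Negative powers of the connection at a limit point.

For $b\in\mathbb Q_p/\mathbb Z_p=\mathbb Z[1/p]/\mathbb Z$ put $\psi(b)=\exp(2\pi\sqrt{-1}\,b)$. Differentials on $E_\delta$ are transported to $x_\delta*b$ by the quasi-isogeny of Lemma 3.3.

**Proposition 4.2.** *For each idèle $\delta$ there are scalars $c_{\delta,n}\in\mathbb C_p^\times$, a non-zero differential $\omega_\delta$ on $E_\delta$, and a bounded $C_{\mathfrak U}$-valued measure $\mu_\delta$ on $\mathbb Z_p$ with the following property. For every $b$, the sequence $c_{\delta,n}^{-1}P(\delta\gamma_n(b)x_n)$ is bounded, and*
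$$f(x_\delta*b,\omega_\delta)=\int_{\mathbb Z_p}\psi(b\beta)\,d\mu_\delta(\beta),\tag{4.1}$$
$$\lim c_{\delta,n}^{-1}P(\delta\gamma_n(b)x_n)=\int_{\mathbb Z_p^\times}\beta^{-1-i}\psi(b\beta)\,d\mu_\delta(\beta).\tag{4.2}$$

*Proof.* Embed the Witt vectors of the residue field of $C_{\mathfrak U}$ in its ring of integers. Let $t$ be the Serre–Tate coordinate on the residue disc of $x_\delta$, lifted to $Y$ by the canonical subgroup. By [Ka2, §4], $\mathcal H$ has a basis with
$$\nabla\omega_{\rm can}=\eta_{\rm can}\,dt/t,\qquad\nabla\eta_{\rm can}=0.$$
In these bases, pull-back by the quotient by the canonical subgroup of order $p^l$ is $\mathrm{diag}(p^l,1)$ up to units. Moreover $\omega_f=\pm\mathsf f(t)\,\omega_{\rm can}^r\,dt/t$, where $\mathsf f(t)$, the value of $f$ at $\omega_{\rm can}$, is a bounded power series in $t-1$.

*The limit of the CM splitting.* Let $\omega_n$ be a Néron differential on $E_n=E_{\delta O_n}$, and $\eta_n$ the multiple of $\eta$ with $\langle\omega_n,\eta_n\rangle=1$. The isogeny $E_n\to E_0$ has degree $p^n$. By Lemma 3.1 it pulls $\eta_0$ back to $\eta_n$ times an element of valuation $\sum_{l=1}^nh(E_l)\le1$.

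Hence there is an integer $c$ such that $p^c\eta_n$ is the pull-back of an integral class on $E_{n-l}$ for all $l\le n$. So $\lim\eta_n$ exists, and its $\omega_{\rm can}$-coordinate is divisible by $p^{l-c}$ for every $l$. It is therefore a non-zero multiple of $\eta_{\rm can}$. Writing $w=c_{\delta,n}\omega_n^i\eta_n^{r-i}$, we find that $\lim c_{\delta,n}^{-1}w$ is a non-zero multiple of $\omega_{\rm can}^i\eta_{\rm can}^{r-i}$.

The same holds at $x_\delta*b$, with the same multiple. Indeed the quasi-isogeny is the identity on the connected and étale parts, so it preserves $\omega_{\rm can}$ and $\eta_{\rm can}$.

*The limit of the integrals.* Choose an étale coordinate $z$ on an affine open of $Y'$ containing the points $y_n=\delta\gamma_n(b)x_n$ for a set of $n$ in $\mathfrak U$. Expand
$$\langle\omega_f,c_{\delta,n}^{-1}\tilde w\rangle=\sum_lA_{n,l}\,(z-z(y_n))^l\,dz.$$
Fix $\rho$ with $|p|^{1/(2p)}<\rho<|p|^{1/(4p)}$. The form $f$ is bounded on integral points and the Gauss–Manin connection is convergent, so $|A_{n,l}|\rho^l$ is bounded independently of $n$ and $l$.

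Each $A_{n,l}$ is the pairing of $c_{\delta,n}^{-1}w$ with the value at $y_n$ of the algebraic section $\nabla_{d/dz}^l(\omega_f/dz)/l!$. Its limit is therefore the corresponding coefficient at $x_\delta*b$. Thus the integrals defining $P$ commute with $\lim$.

*Computation.* Let $t_0=t(x_\delta)$. In the Serre–Tate description of $T_pE_\delta$, the vector $\varepsilon_1$ is a system of $p$-power roots of $t_0$ and $\varepsilon_2$ is a system of roots of unity. Replacing $\varepsilon_1$ by $\varepsilon_1+b\varepsilon_2$ gives $t(x_\delta*b)=t_0\psi(u'b)$, with $u'\in\mathbb Z_p^\times$ independent of $b$. Define a measure $\mu$ by $\mathsf f(t_0t)=\int t^\beta d\mu(\beta)$.

The horizontal extension of $\omega_{\rm can}^i\eta_{\rm can}^{r-i}$ from any of the points $x_\delta*b$ is
$$\big(\omega_{\rm can}-\log(t/t_0)\,\eta_{\rm can}\big)^i\,\eta_{\rm can}^{r-i}.$$
Its pairing with $\omega_f$ is $(-\log(t/t_0))^i\,\mathsf f(t)\,dt/t$ up to a non-zero constant. Since $\log$ vanishes at roots of unity, integration by parts gives
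$$\frac1p\sum_{\zeta^p=1}\int_\zeta^1(-\log t)^i\,t^\beta\,\frac{dt}t=\begin{cases}i!\,\beta^{-1-i}&\text{if }\beta\in\mathbb Z_p^\times,\\0&\text{if }\beta\in p\mathbb Z_p.\end{cases}$$
Integrate this identity against $\psi(u'b\beta)\,d\mu(\beta)$, and let $\mu_\delta$ be the image of $\mu$ under multiplication by $u'$. We obtain (4.1), and (4.2) up to a non-zero constant independent of $b$, which we absorb in the $c_{\delta,n}$. ∎

### 4.2. Linear independence of the measures.

The group $G=\varprojlim\widehat K^\times/K^\times\widehat O_n^\times$ has an open subgroup isomorphic to $\mathbb Z_p$. So $G=\Delta\times\Gamma$ with $\Delta$ finite and $\Gamma\cong\mathbb Z_p$.

Let $\Delta_0\subset\Delta$ consist of the classes represented by idèles with trivial $p$-component. Equivalently, the $p$-component of any representative lies in $K^\times\mathbb Q_p^\times$. Let $D'$ be the product of the primes other than $p$ which ramify in $K$. For $d\mid D'$, let $\kappa_d$ be an idèle which is a uniformizer at the primes dividing $d$ and $1$ elsewhere.

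**Lemma 4.3.** *The $\kappa_d$, for $d\mid D'$, form a set of representatives of $\Delta_0$.*

*Proof.* An idèle $g$ with $g_p=1$ is trivial in $G$ if and only if $g_\ell\in\mathbb Q_\ell^\times\mathcal O_{K,\ell}^\times$ for all $\ell\ne p$. Indeed, an element of $K^\times$ lying in $\mathbb Q_p^\times\subset K_p^\times$ is rational. The group $K_\ell^\times/\mathbb Q_\ell^\times\mathcal O_{K,\ell}^\times$ is $\mathbb Z$, $0$ or $\mathbb Z/2$ according as $\ell$ is split, inert or ramified. Now take torsion subgroups. ∎

Choose a set $\Delta_1$ of idèles, units at $p$, representing $\Delta/\Delta_0$. It satisfies the hypothesis of Proposition 3.4. From now on we represent $\Delta$ by the $\delta\kappa_d$, with $\delta\in\Delta_1$ and $d\mid D'$.

**Proposition 4.4.** *Let $U\subset\mathbb Z_p^\times$ be open, compact and non-empty. The restrictions to $U$ of the measures $\mu_{\delta\kappa_d}$ are linearly independent over $C_{\mathfrak U}$.*

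*Proof.* For $\delta\in\Delta_1$, extend $\varepsilon_1,\varepsilon_2$ to a basis of the full Tate module of $E_\delta$. We arrange that $\varepsilon_2/N$ generates the $\Gamma_0(N)$-structure and that $\langle d\varepsilon_1,\varepsilon_2\rangle$ is the Tate module of $E_{\delta\kappa_d}$ for all $d\mid D'$. This is possible because $D'$ is prime to $pN$.

This basis places $x_\delta$ on a geometric component of the modular curve of each full level. For some $u_\delta\in\widehat{\mathbb Z}^\times$, these components are uniformized by the curves $\mathbb C/(\mathbb Z\tau+\mathbb Z)$ with basis $(\tau,u_\delta)$. We also write $u_\delta$ for its $p$-component.

By Lemma 3.3, the point $x_{\delta\kappa_d}*b$ corresponds to the lattice $\mathbb Zd(\tau+b')+\mathbb Z$, where $b'\in\mathbb Z[1/p]$ is congruent to $u_\delta b$ modulo $\mathbb Z_p$. Every locally constant $\varphi:\mathbb Z_p\to\overline{\mathbb Q}$ is a combination of the functions $\psi(b\beta)$. So (4.1) shows that, up to a non-zero factor independent of $\varphi$, the integral $\int\varphi\,d\mu_{\delta\kappa_d}$ is the value at $x_\delta$ of the modular form over $\overline{\mathbb Q}$ with expansion
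$$g_{\delta,d,\varphi}(q)=\sum_{n\ge1}\varphi(u_\delta n)\,a_{n/d}\,q^n.$$
Here $a_{n/d}=0$ if $d\nmid n$.

Suppose that the measures are dependent on $U$. Consider the matrix $(g_{\delta,d,\varphi})$, with columns indexed by $(\delta,d)$ and rows by the $\varphi$ supported in $U$. Each maximal minor is a section, defined over $\overline{\mathbb Q}$, of a line bundle on a product of connected modular curves indexed by $\Delta_1$. It vanishes at $(x_\delta)_\delta$, which is a generic point by Proposition 3.4. Hence it vanishes identically. There are thus $c_{\delta,d}\in\overline{\mathbb Q}[[q_\delta:\delta\in\Delta_1]]$, not all zero, such that
$$\sum_{\delta,d}c_{\delta,d}\,g_{\delta,d,\varphi}(q_\delta)=0\quad\text{for all }\varphi\text{ supported in }U.\tag{4.3}$$
Choose $c_{\delta_0,d_0}\ne0$ with $d_0$ minimal.

Every non-empty open subset of $\mathbb Z_p^\times$ contains infinitely many primes $\ell$ with $a_\ell\ne0$. If $f$ has no CM, this holds because $a_\ell=0$ only on a set of density zero [Se, Thm. 15]. Otherwise $a_\ell\neq0$ for almost all $\ell$ split in the CM field of $f$, and we use Assumption 1.1(b).

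Take such an $\ell\nmid D'$ with $\beta=u_{\delta_0}d_0\ell\in U$. In (4.3) let $\varphi$ be the characteristic function of $\beta+p^l\mathbb Z_p$, and let $l\to\infty$. We find that
$$c_{\delta_0,d_0}\,a_\ell\,q_{\delta_0}^{d_0\ell}$$
belongs to the ideal generated by the $q_\delta^{n_\delta}$, for those $\delta\ne\delta_0$ such that $n_\delta=d_0\ell\,u_{\delta_0}/u_\delta$ is a positive integer. These exponents tend to infinity with $\ell$. Hence $c_{\delta_0,d_0}$ lies in every power of the ideal $(q_\delta:\delta\ne\delta_0)$. So it is zero, a contradiction. ∎

### 4.3. The proof of Theorem 4.1.

Suppose that the theorem fails. Then for some $j$ and infinitely many $n$ there is a character $\chi_n\in\Xi$ of type $j$ with $n(\chi_n)=n$ and $\mathrm{loc}_{\mathfrak p}z_{\chi_n}=0$. Fix one character $\chi_*$ of type $j$ and write $\chi_n=\chi_*\nu_n$, where $\nu_n$ is a finite order character of $G$.

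Let $G_n$ be the image of $S_n$ in $G$. For large $n$ it lies in $\Gamma$, it has index $p$ in $G_{n-1}$, and it is the kernel of $\nu_n|_\Gamma$.

Choose a finite extension $F_0/\mathbb Q_p$ containing $K$, the coefficients of $f$, the values of $\chi_*$ and the $|\Delta|$-th roots of unity, and take $v$ defined over $F_0$. Choose $e\ge1$ such that the cyclotomic character of $G_{F_0}$ takes every value in $1+p^e\mathbb Z_p$.

Letting $G_{F_0}$ act on coefficients, we see that $\mathrm{loc}_{\mathfrak p}z_\chi=0$ for every conjugate $\chi$ of $\chi_n$. These conjugates include $\chi_n\nu$ for all characters $\nu$ of $G/\Delta G_{n-e}$. By Fourier inversion, the sum in Proposition 3.2 vanishes on each coset of $\Delta G_{n-e}$. Apply this to the coset of $\gamma_n(b)$. For every $b\in\mathbb Z[1/p]$ and all large $n$ in our set we obtain
$$\sum_{\delta\in\Delta}\chi_n(\delta)^{-1}\sum_{b'\in p^{-e}\mathbb Z/\mathbb Z}\chi_n(\gamma_n(b'))^{-1}P\big(\delta\gamma_n(b+b')x_n\big)=0.\tag{4.4}$$

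Take $\mathfrak U$ on this set of $n$. The character $b'\mapsto\chi_n(\gamma_n(b'))$ of $p^{-e}\mathbb Z/\mathbb Z$ is faithful. Along $\mathfrak U$ it therefore equals $\psi(\beta_0b')$ for a fixed $\beta_0\in\mathbb Z_p^\times$.

Divide (4.4) by one of the numbers $\chi_n(\delta)^{-1}c_{\delta,n}$ of largest absolute value, and pass to the limit. By (4.2) there are $c_\delta\in C_{\mathfrak U}$, independent of $b$ and not all zero, such that
$$\sum_{\delta\in\Delta}c_\delta\int_{\beta_0+p^e\mathbb Z_p}\beta^{-1-i}\psi(b\beta)\,d\mu_\delta(\beta)=0\quad\text{for all }b.$$
The functions $\beta^{-1-i}\psi(b\beta)$ span a dense subspace of the continuous functions on $\beta_0+p^e\mathbb Z_p$. So $\sum c_\delta\mu_\delta$ vanishes on this set, contradicting Proposition 4.4. ∎

## 5. Applications to Selmer groups.

We follow Kolyvagin's method, as developed in [BD], [Ne] and [CH, §7]. Those references impose conditions on $p$, so we give the argument in full.

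**Theorem 5.1.** *Let $\chi\in\Xi$ satisfy $n(\chi)>s$, $\hat\chi^4\ne1$ and $z_\chi\ne0$. Then $H^1_f(K,V_\chi)=Fz_\chi$.*

We have $V_\chi^*(1)\cong V_{\chi^{-1}}$. By (W) and local duality, over any finite extension of a non-archimedean completion of $K$:

- the groups $H^0$ and $H^2$ of $V_{\chi^{\pm1}}$ vanish;
- away from $p$ the group $H^1$ vanishes;
- above $p$ we have $H^1_f=H^1_g$.

The middle term of (2.1) is de Rham, so the classes of CM points lie in the Selmer groups.

### 5.1. A reciprocity law.

Put $n=n(\chi)$ and $T_\chi=T\otimes\hat\chi$. Let $H/K$ be the class field of $K^\times U_n$. Scale $v$ to be integral at $x_n$. Then $y=\mathrm{cl}(x_n,v)$ lies in $H^1(H,T_\chi)$, and $z=\mathrm{cores}_{H/K}\,y$ represents $z_\chi$. Let $z'\in H^1_f(K,T_\chi^*(1))$ be locally trivial at the primes dividing $N_0m$. We use the same letters for cocycles representing these classes.

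**Lemma 5.2.** *Let $M\ge1$, let $\ell\nmid pNm$ be inert in $K$, and let $\Phi\in G_{\mathbb Q}$ be an arithmetic Frobenius at $\ell$. Assume that $p^M$ divides $\ell+1$ and $\tilde a_\ell$, and that $\Phi^2$ fixes $H$ and the $p^M$-th roots of all $p$-units of $K$. Then, with $\Phi$ acting through $T$,*
$$\langle\Phi^{-1}z(\Phi^2),z'(\Phi^2)\rangle\equiv0\pmod{p^M}.$$

*Proof.* The $\ell+1$ points $\ell$-isogenous to $x_n$ are defined over an abelian extension $H_\ell$ of $K$. They are permuted simply transitively by $C=\mathrm{Gal}(H_\ell/H)\cong\mathbb F_{\ell^2}^\times/\mathbb F_\ell^\times$. The prime $\ell\mathcal O_K$ splits completely in $H$, and its factors are totally ramified in $H_\ell$. The character $\hat\chi$ is trivial on its decomposition groups.

Let $y_\ell\in H^1(H_\ell,T_\chi)$ be the class of one of these points with the vector $v$. It satisfies two relations. First, $\mathrm{cores}_{H_\ell/H}\,y_\ell=\tilde a_\ell y$. Second, $x_n$ is supersingular at $\ell$, so the $\ell$-isogeny reduces to Frobenius. Specializing (2.1) to characteristic $\ell$ then shows that $y_\ell$ is unramified at the place of $\Phi$, with Frobenius value $\Phi y(\Phi^2)$ modulo $(\Phi^2-1)T$.

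*The derived class.* By Shapiro's lemma, represent $y_\ell$ by a cocycle $\mathsf y:G_H\to T_\chi\otimes\mathcal O[C]$. After changing it by a coboundary, its augmentation is $\mathrm{aug}(\mathsf y)=\tilde a_\ell y$. Fix a surjection $\log:C\to\mathbb Z/p^M$ and put $\partial(t\otimes g)=\log(g)\,t\in T_\chi/p^M$. Since
$$\partial(gx)=g\,\partial(x)+\log(g)\,g\,\mathrm{aug}(x)$$
and $p^M\mid\tilde a_\ell$, the map $\mathsf d=\partial\circ\mathsf y$ is a cocycle. We compute the local pairings of $\mathrm{cores}_{H/K}\,\mathsf d$ with $z'$.

*At $\ell$.* Let $\sigma$ generate tame inertia, with $\log\sigma=1$. Let $\phi$ be a Frobenius element of $H$ with trivial image in $C$; it acts on $T_\chi$ as $\Phi^2$. Locally $\mathsf y$ is the sum of the coboundary of some element $x$ and of the unramified cocycle with value $\Phi y(\phi)\otimes\sum_{g\in C}g$ at $\phi$. Taking augmentations gives
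$$(\Phi^2-1)\,\mathrm{aug}(x)=\big(\tilde a_\ell-(\ell+1)\Phi\big)y(\phi)=-\ell\,\Phi^{-1}(\Phi^2-1)\,y(\phi).$$
By (W), $\Phi^2-1$ is injective on $T$. Hence $\mathsf d(\sigma)=\mathrm{aug}(x)\equiv\Phi^{-1}y(\phi)$ modulo $p^M$.

As $H_\ell/K$ is abelian, the same computation applies to all conjugates of $\mathsf d$. Summing them, we get $(\mathrm{cores}\,\mathsf d)(\sigma)\equiv\Phi^{-1}z(\Phi^2)$. The local pairing with the unramified class $z'$ is therefore a unit times the expression in the statement.

*At $p$.* By class field theory, the Frobenius in $C$ of a prime of $H$ above $p$ is the class modulo $\ell$ of a $p$-unit of $K$. By hypothesis it is a $p^M$-th power. So this prime splits completely in the subextension $H'/H$ of degree $p^M$. Locally $\mathsf d$ is then the reduction of an integral combination of conjugates of $\mathrm{cores}_{H_\ell/H'}\,y_\ell$. These lie in $H^1_f$, and pair to zero with $z'$.

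*Elsewhere.* At the primes dividing $N_0m$ the class $z'$ is trivial. At the remaining primes $\mathsf y$ and $z'$ are unramified by (W), so the pairing vanishes.

The local pairings sum to zero, which proves the lemma. ∎

### 5.2. The proof of Theorem 5.1.

The form $f$ does not have CM by $K$. Otherwise every prime ramified in $K$ would divide $N$ and so equal $p$, contrary to Assumption 1.1(b). Thus $V_\chi$ and $V_{\chi^{-1}}$ are absolutely irreducible. They are not isomorphic, since their determinants differ.

Let $\mathsf c$ be complex conjugation. Let $\Omega$ be the compositum of $H$, $K(\mu_{p^\infty})$ and the fields cut out by $V$ and $\hat\chi$. Let $\Omega'$ be obtained from $\Omega$ by adjoining all $p$-power roots of $p$-units of $K$. Both fields are Galois over $\mathbb Q$. We claim that restriction to $G_{\Omega'}$ is injective on $H^1(K,V_{\chi^{\pm1}})$.

Some $g\in G_K$ acts on $V$ as a scalar of infinite order. In the CM case, take $g_0\mathsf cg_0\mathsf c$ for a suitable $g_0\in G_K$ fixing the CM field of $f$. In the non-CM case, the Lie algebra of the image is reductive and acts absolutely irreducibly [Ri], and its centre is non-zero because $\det V$ has infinite order.

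Then $g\mathsf cg\mathsf c$ is central in $\mathrm{Gal}(\Omega/K)$ and acts on $V_{\chi^{\pm1}}$ by a scalar different from $1$. So $H^1(\Omega/K,V_{\chi^{\pm1}})=0$. Also, $G_K$ acts on $\mathrm{Gal}(\Omega'/\Omega)$ by the cyclotomic character, so this group has no non-zero equivariant map to $V_{\chi^{\pm1}}$. The claim follows by inflation–restriction.

The formula $z^{\mathsf c}(g)=\mathsf c\,z(\mathsf cg\mathsf c)$ exchanges the Selmer groups of $V_\chi$ and $V_{\chi^{-1}}$. If their dimension exceeds one, choose $z'$ linearly independent of $z^{\mathsf c}$. After multiplication by a power of $p$, it satisfies the conditions of §5.1. By the claim and Schur's lemma, the image of the homomorphism
$$(z,z'^{\mathsf c},z^{\mathsf c},z'):G_{\Omega'}\to V_\chi^2\oplus V_{\chi^{-1}}^2$$
spans the target over $F$.

Let $g\in G_{\Omega'}$. By Chebotarev's theorem there are Frobenius elements $\Phi$ arbitrarily close to $\mathsf cg$. They satisfy the hypotheses of Lemma 5.2 for arbitrarily large $M$. Since $(\mathsf cg)^2=(\mathsf cg\mathsf c)g$, we obtain
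$$\big\langle z^{\mathsf c}(g)+\mathsf c\,z(g),\ z'(g)+\mathsf c\,z'^{\mathsf c}(g)\big\rangle=0.$$
Thus a non-zero quadratic form vanishes on an additive subgroup which spans the whole space. By polarization this is impossible. ∎

**Corollary 5.3.** *We have $H^2(\mathcal O_K[1/pN],V_\chi)=0$ for all but finitely many $\chi\in\Xi$. Moreover $\dim H^1_f(K_n,V)-p^n$ is constant for large $n$.*

*Proof.* The local groups $H^2$ vanish. By Poitou–Tate duality, the global $H^2$ is therefore dual to the group of everywhere locally trivial classes in $H^1(K,V_{\chi^{-1}})$. For almost all $\chi$ this group is zero, by Theorems 4.1 and 5.1 applied to $\chi^{-1}$.

After extension of scalars, $H^1_f(K_n,V)$ is the direct sum of the $H^1_f(K,V_\chi)$ over the $p^n$ characters of $\mathrm{Gal}(K_n/K)$. These characters have type $0$, and outside a fixed finite set each summand has dimension one. ∎

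## References

[AI] F. Andreatta, A. Iovita, *Katz type p-adic L-functions for primes p non-split in the CM field*, Comment. Math. Helv. (2024); arXiv:1905.00792.

[Be] A. Beilinson, *On the crystalline period map*, Camb. J. Math. 1 (2013).

[BO] P. Berthelot, A. Ogus, *F-isocrystals and de Rham cohomology I*, Invent. Math. 72 (1983).

[BD] M. Bertolini, H. Darmon, *Kolyvagin's descent and Mordell–Weil groups over ring class fields*, J. reine angew. Math. 412 (1990).

[BDP] M. Bertolini, H. Darmon, K. Prasanna, *Generalized Heegner cycles and p-adic Rankin L-series*, Duke Math. J. 162 (2013).

[Bur] A. Burungale, *On the non-triviality of the p-adic Abel–Jacobi image of generalised Heegner cycles modulo p, II: Shimura curves*, arXiv:1504.02342.

[Buz] K. Buzzard, *Analytic continuation of overconvergent eigenforms*, J. Amer. Math. Soc. 16 (2003).

[CH] F. Castella, M.-L. Hsieh, *Heegner cycles and p-adic L-functions*, Math. Ann. 370 (2018).

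[CN] P. Colmez, W. Nizioł, *On the cohomology of p-adic analytic spaces, I: The basic comparison theorem*, arXiv:2104.13448.

[Co1] C. Cornut, *Mazur's conjecture on higher Heegner points*, Invent. Math. 148 (2002).

[Co2] C. Cornut, *Non-trivialité des points de Heegner*, C. R. Math. Acad. Sci. Paris 334 (2002).

[CV] C. Cornut, V. Vatsal, *Nontriviality of Rankin–Selberg L-functions and CM points*, in L-functions and Galois representations, Cambridge Univ. Press, 2007.

[DN] F. Déglise, W. Nizioł, *On p-adic absolute Hodge cohomology and syntomic coefficients, I*, Comment. Math. Helv. 93 (2018).

[Ed] B. Edixhoven, *Special points on products of modular curves*, Duke Math. J. 126 (2005).

[FW] Y. Fan, X. Wan, *p-adic Waldspurger formula for non-split primes and converse of Gross–Zagier and Kolyvagin theorem*, arXiv:2304.09806.

[Hi] H. Hida, *The Iwasawa μ-invariant of p-adic Hecke L-functions*, Ann. of Math. 172 (2010).

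[Ho1] B. Howard, *Special cohomology classes for modular Galois representations*, arXiv:1202.6355.

[Ho2] B. Howard, *Variation of Heegner points in Hida families*, Invent. Math. 167 (2007).

[JLZ] D. Jetchev, D. Loeffler, S. L. Zerbes, *Heegner points in Coleman families*, Proc. London Math. Soc. 122 (2021).

[Ka1] N. Katz, *p-adic properties of modular schemes and modular forms*, Lecture Notes in Math. 350, 1973.

[Ka2] N. Katz, *Serre–Tate local moduli*, Lecture Notes in Math. 868, 1981.

[MZ] L. Marannino, F. Zerman, *The Heegner point ultra-Kolyvagin system*, arXiv:2612.20947.

[Ma] B. Mazur, *Modular curves and arithmetic*, Proc. ICM Warsaw, 1983.

[Ne] J. Nekovář, *Kolyvagin's method for Chow groups of Kuga–Sato varieties*, Invent. Math. 107 (1992).

[Pi] J. Pila, *O-minimality and the André–Oort conjecture for* $\mathbb C^n$, Ann. of Math. 173 (2011).

[Ri] K. Ribet, *Galois representations attached to eigenforms with Nebentypus*, Lecture Notes in Math. 601, 1977.

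[Sa] T. Saito, *Modular forms and p-adic Hodge theory*, Invent. Math. 129 (1997).

[Se] J.-P. Serre, *Quelques applications du théorème de densité de Chebotarev*, Publ. Math. IHÉS 54 (1981).

[Sh] X. Shao, *Hyodo–Kato cohomology in rigid geometry: some foundational results*, arXiv:2502.13315.

[Va] V. Vatsal, *Special values of anticyclotomic L-functions*, Duke Math. J. 116 (2003).
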